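# Robust Gaussian estimation is hard for all efficient algorithms, assuming circular-secure LWE

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main computational barriers in robust Gaussian estimation are known only for restricted classes of algorithms, such as statistical query (SQ) algorithms. We prove them for all polynomial-time algorithms, up to log log factors. We assume that Learning with Errors (LWE) is exponentially hard in the circular form used for fully homomorphic encryption. The results cover robust mean and covariance estimation, regression with contaminated responses, Massart halfspaces with Gaussian marginals, and mixtures of $\omega(\log\log d)$ Gaussians. One of our two reductions is generic: any sufficiently weak moment-matching perturbation of a Gaussian along a hidden direction is pseudorandom.

## 1. Introduction

### 1.1 What was known

**Regression with contaminated responses.** Diakonikolas, Gao, Kane, Pensia and Xie [DGKPX26] study the model

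$$x\sim N(0,I_d),\qquad y\mid x\sim(1-\epsilon)N(\langle\beta,x\rangle,\sigma^2)+\epsilon Q_x,\tag{1}$$

where $Q_x$ is arbitrary. With $d^2/\epsilon^2$ samples, their minimax error is of order $\sigma\epsilon/\sqrt{\log d}$, while median regression achieves $O(\sigma\epsilon)$. They prove SQ and low-degree lower bounds of $d^{\Omega(B^2)}$ for error $\sigma\epsilon/B$.

**Mean and covariance.** Here the samples come from a law within total variation (TV) distance $\epsilon$ of a Gaussian. Error $O(\epsilon)$ is statistically achievable. Polynomial-time algorithms achieve $O(\epsilon\sqrt{\log(1/\epsilon)})$ for the mean and $O(\epsilon\log(1/\epsilon))$ for the covariance [DKKLMS16]. Whether $O(\epsilon)$ is achievable in time $\mathrm{poly}(d/\epsilon)$ is a basic question of the area. Diakonikolas, Kane and Stewart [DKS17] ruled it out for SQ algorithms by hiding a moment-matching distribution in an unknown direction.

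**Massart halfspaces.** Here $x\sim N(0,I_d)$, and the label of an affine halfspace is flipped with an unknown probability $\eta(x)\le\eta<1/2$. For excess error $\epsilon$ there is a $d^{O(\log(1/\epsilon))}$ algorithm and a matching SQ lower bound [DKKTZ22].

**Earlier reductions.** To my knowledge, no reduction from a standard assumption gave superpolynomial hardness for any of these problems. The closest results are these.

- Hopkins and Li [HL19] treat mean estimation for non-Gaussian "resilient" distributions, under a variant of the small-set expansion hypothesis.
- Brennan and Bresler [BB19] obtain polynomial sample gaps for robust sparse mean estimation from a variant of planted clique.
- LWE gives hardness for Massart halfspaces with non-Gaussian marginals [DKMR22], and for agnostic learning with Gaussian marginals [Tie23, DKR23, HJ26].
- Lattice assumptions give hardness of learning mixtures of about $\sqrt d$ Gaussians [BRST21]. Gupte, Vafa and Vaikuntanathan [GVV22] lowered this to $(\log d)^{1+c}$ components, given polynomially many samples. They asked about fewer components, and about the moment-matching mixtures of [DKS17].

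### 1.2 The assumption

Let $q$ be a prime in $[\ell^{10},2\ell^{10}]$ and let $\Lambda=\lceil\log_2q\rceil$. Draw a uniform secret $w\in\mathbb Z_q^\ell$. Write $w^{(1)},\dots,w^{(\ell\Lambda)}$ for its bits, and put $\bar w=(-w,1)$.

An *encryption* of $\mu\in\mathbb Z_q$ is $(a,\langle a,w\rangle+\mu+e)$, where $a\in\mathbb Z_q^\ell$ is uniform and $e$ is a discrete Gaussian of standard deviation $\sqrt\ell$. A *real key* consists of the following independent encryptions:

1. $R=3(\ell+1)\Lambda$ encryptions of $0$;
2. an encryption $K_{p,i,u}$ of $2^uw^{(p)}\bar w_i$, for each $p\le\ell\Lambda$, $i\le\ell+1$ and $0\le u<\Lambda$.

This is a public key together with Gentry–Sahai–Waters encryptions [GSW13] of the bits of its own secret. A *null key* is a uniformly random array of the same shape.

> **Assumption H($\alpha$).** There is $c>0$ such that, for all large $\ell$, no circuit of size $2^{c\ell^\alpha}$ distinguishes a real key from a null key with advantage $1/4$.

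This is a quantitative form of the circular-security assumption used to bootstrap fully homomorphic encryption; see [MV24]. It is not known to follow from plain LWE. The best attacks I know of are those on plain LWE, which take time $2^{\Theta(\ell)}$.

The analogous assumption for plain LWE, with $\alpha<1$, is used in [GVV22, DKR23]. Some such quantitative assumption is to be expected, since the problems above have quasi-polynomial algorithms.

The proofs work for any distribution of $w$. About the errors, they use only that all are at most $\ell$ in absolute value with probability $1-o(1)$. Call such a real key *good*.

### 1.3 Results

Algorithms are randomized circuits, and their size includes the samples they read. Lower bounds for them apply in particular to uniform algorithms. Estimators and learners must succeed with probability $0.9$. A test *distinguishes* a law $P_0$ from a family $\mathcal P$ if, on i.i.d. samples, it accepts with probability at most $1/3$ under $P_0$ and at least $2/3$ under every $P\in\mathcal P$.

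Throughout, fix $\alpha\in(1/2,1]$, assume H($\alpha$), and put

$$m_0=(\log d)^{1/\alpha-1}\log\log d .$$

For $\alpha=1$ this is $\log\log d$.

**Theorem A.** Fix $\gamma>0$. No algorithm of size $d^{O(1)}$ does any of the following.

- **(a)** For $\epsilon=d^{-\gamma}$, given samples from any law within TV distance $\epsilon$ of $N(\mu,I_d)$, estimate $\mu$ with error $o(\epsilon\sqrt{\log(1/\epsilon)}/m_0)$.
- **(b)** For $\epsilon=d^{-\gamma}$, given samples from any law within TV distance $\epsilon$ of $N(0,\Sigma)$ with $I\preceq\Sigma\preceq2I$, estimate $\Sigma$ with operator-norm error $o(\epsilon\log(1/\epsilon)/m_0^2)$.
- **(c)** For a given $\epsilon\in[1/d,1/2)$, constant or not, estimate $\beta$ in model (1) with error $o(\sigma\epsilon/\sqrt{m_0\log\log d})$. This holds even if $\sigma=1$ and $\|\beta\|\le1$.
- **(d)** Learn halfspaces under $N(0,I_d)$ to excess error $1/d$, with Massart noise at most $1/\log d$ and any efficiently evaluable hypothesis.
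- **(e)** For $k/m_0\to\infty$, learn mixtures of $k+1$ Gaussians to TV distance $d^{-\gamma}$, with any efficiently evaluable density as output.

For $\alpha=1$, this determines the best polynomial-time errors up to log log factors:

| Problem | Statistical optimum | Polynomial-time algorithm | Barrier proved here |
|---|---|---|---|
| Mean | $\epsilon$ | $\epsilon\sqrt{\log(1/\epsilon)}$ | $\epsilon\sqrt{\log(1/\epsilon)}/\log\log(1/\epsilon)$ |
| Covariance | $\epsilon$ | $\epsilon\log(1/\epsilon)$ | $\epsilon\log(1/\epsilon)/(\log\log(1/\epsilon))^2$ |
| Regression (1) | $\sigma\epsilon/\sqrt{\log d}$ | $\sigma\epsilon$ | $\sigma\epsilon/\log\log d$ |

Weaker assumptions already exclude the statistical optimum. Any $\alpha>2/3$ suffices for (a) and (b), and any $\alpha>1/2$ suffices for (c).

Theorem A follows from two general theorems. Let $\phi$ be the density of $G\sim N(0,1)$. For a law $A$ on $\mathbb R$ and a unit vector $v$, let $P_v^A$ be the product of $A$ along $v$ and the standard Gaussian on $v^\perp$.

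**Theorem B (moment matching is pseudorandom).** Fix $\gamma>0$ and let $m/m_0\to\infty$. Let $A$ have density $(1+h)\phi$, where $|h|\le d^{-\gamma}$ and the function $h$ has variation $d^{O(1)}$. If $A$ matches the first $m$ moments of $N(0,1)$, then no test of size $d^{O(1)}$ distinguishes $N(0,I_d)$ from $\{P_v^A:\|v\|=1\}$.

Exact matching is not needed. It suffices that the projection $h_{\le m}$ of $h$ onto polynomials of degree at most $m$ has $L^2(\phi)$ norm $d^{-\omega(1)}$.

The second theorem has no weak-signal restriction. Let $\theta(z)=0$ for $|z|\le B$, and let $\theta(z)$ be the integer nearest to $z$ otherwise. Call a law of $(x,J)\in\mathbb R^d\times\mathbb Z$ a *$B$-hint* if $x\sim N(0,I_d)$ and there is a unit vector $v$ such that, for **every** $x$, with $z=\langle v,x\rangle$,

$$\Pr[J\ne\theta(z)\mid x]\le\frac1{\log d},\qquad \mathbb E[(J-z)^2\mid x]\le2B^2 .$$

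**Theorem C (hints are pseudorandom).** Let $d$ be large and let $B$ be an integer with $\log\log d\le B\le\sqrt{\log d}$. There is a law $P_0$, under which $x\sim N(0,I_d)$ is independent of $J$ and $\mathbb EJ^2\le1/4$, such that any test distinguishing $P_0$ from the $B$-hints has size at least

$$d^{-1}\exp\!\left(c'\Big(\frac{B^2\log d}{(\log\log d)^2}\Big)^{\alpha}\right),$$

where $c'>0$ is a constant.

For $\alpha=1$ and $B\gg\log\log d$, the bound is $d^{\Omega(B^2/(\log\log d)^2)}$. Section 5 transfers it to regression with error $\sigma\epsilon/(5B)$. This extends the SQ bound of [DGKPX26] to all algorithms, losing $(\log\log d)^2$ in the exponent.

### 1.4 The idea

Coordinates are indexed by points of a finite vector space, and $v$ is the normalized indicator of a low-degree curve whose coefficients are the secret $w$. The reduction draws an honest Gaussian $x$ and homomorphically computes an encrypted label that depends on $\langle v,x\rangle$.

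It cannot decrypt this label. Instead, it turns the random part of the ciphertext into a polynomial $\xi$ on the coordinates, whose restriction to the curve determines the encryption mask. It then resamples every coordinate where $\xi\ne0$.

If $\xi$ vanishes on the curve, then the mask is zero and $\langle v,x\rangle$ is unchanged, so the label is correct and unencrypted. Otherwise almost the whole curve is resampled, and moment matching makes the remaining correlation negligible.

## 2. The sampler

Elements of $\mathbb Z_q$ are represented in $(-q/2,q/2)$. Our reductions only draw Gaussians, copy them, and compute with their truncations. A test of size $S$ therefore needs only $\mathrm{poly}(S,d)$ bits of each real number, and we omit the exponentially small error in sampling those bits.

### 2.1 Homomorphic evaluation

The *phase* of $C=(a,b)\in\mathbb Z_q^{\ell+1}$ is $\mathrm{ph}(C)=\langle C,\bar w\rangle=b-\langle a,w\rangle$. The following lemma is standard bootstrapping [Gen09, GSW13, BV14, AP14]. We include a proof to fix the parameters.

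**Lemma 1.** Given part 2 of a good key and a Boolean circuit $M$ mapping the bits of $w$ to $\mathbb Z_q$, one can compute, in time $\mathrm{poly}(|M|,\ell)$, a vector whose phase is within $\ell^4/2$ of $M(w)$.

*Proof.* Write the entries of $C$ in binary as $C_i=\sum_uC_{i,u}2^u$, and put $T_p(C)=\sum_{i,u}C_{i,u}K_{p,i,u}$. The phase of $T_p(C)$ is within $E_0=(\ell+1)\Lambda\ell$ of $w^{(p)}\mathrm{ph}(C)$.

We first show how to apply any function $g:\mathbb Z_q\to\mathbb Z_q$ to a phase. Write $\mathrm{ph}(C)=b+\sum_pn_pw^{(p)}$, where the $n_p$ are known. For all $z\in\mathbb Z_q$, define

$$D_z^0=(0,g(z)),\qquad D_z^p=D_z^{p-1}+T_p\big(D^{p-1}_{z+n_p}-D_z^{p-1}\big).$$

Up to an error of $E_0$, the phase of $D_z^p$ equals that of $D^{p-1}_{z+n_pw^{(p)}}$. By induction it is within $pE_0$ of $g(z+\sum_{p'\le p}n_{p'}w^{(p')})$. So $D_b^{\ell\Lambda}$ has phase within $E_1=\ell\Lambda E_0$ of $g(\mathrm{ph}(C))$. Call this operation a *lookup*.

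Let $\Delta=\lfloor q/4\rfloor$, and represent a bit by a vector whose phase is within $E_1$ of $\Delta$ times the bit. The input bits are represented by $T_p((0,\Delta))$.

The sum of two representations has phase within $2E_1<\Delta/2$ of $0$, $\Delta$ or $2\Delta$. One lookup therefore evaluates a NAND gate. Finally, use lookups to rescale the $u$-th output bit to $2^u$ times that bit, and add the results. The error is at most $\Lambda E_1=O(\ell^3\log^3\ell)$. ∎

### 2.2 The hidden curve

Given $d$ and an integer $2\le t\le\log d$, set

$$\ell=\Big\lfloor\frac{t\log d}{50\log\log d}\Big\rfloor .\tag{2}$$

For large $d$ we have $\ell\le\log^2d$, $q\le(\log d)^{21}$ and $q^{\ell/t}\le\sqrt d$. Also, $\ell^\alpha/\log d\to\infty$ whenever $t/m_0\to\infty$.

Let $\mathbb F$ be a field of order $Q=q^k\le d^{1/4}$, with trace $\mathrm{Tr}:\mathbb F\to\mathbb Z_q$. Put $r=\lceil\ell/(kt)\rceil$. Pad $w$ with zeros and use a basis of $\mathbb F$ to regard it as $(w_0,\dots,w_{t-1})\in(\mathbb F^r)^t$. Define

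$$W(T)=\sum_{i<t}w_iT^i,\qquad I=\mathbb F\times\mathbb F^r,\qquad v=\frac1{\sqrt Q}\sum_{s\in\mathbb F}\mathbf e_{(s,W(s))}\in\mathbb R^I .$$

The values $W(s)$ form a packed secret sharing of $w$, as in [FY92, Kra93]. We have $|I|\le Q^2q^{\ell/t}\le d$. We work in $\mathbb R^I$ and fill the remaining coordinates with independent Gaussians.

Let $\mathcal C$ be the set of polynomials over $\mathbb F$ of degree at most $2t-2$, and let $L=|\mathcal C|=Q^{2t-1}$. For $c\in\mathcal C$, let $\pi(c)\in\mathbb Z_q$ be the trace of its coefficient of $T^{t-1}$.

A *random table* is a function $\xi:I\to\mathbb F$ of the form

$$\xi(s,j)=c_0(s)+F(s)\cdot j,$$

where $c_0\in\mathcal C$ and the $\mathbb F^r$-valued polynomial $F$ of degree less than $t$ are independent and uniform. Its restriction to the curve is $c_\xi=c_0+F\cdot W$, which is uniform in $\mathcal C$.

**Lemma 2.** There is a $\mathrm{poly}(|M|,d)$-time sampler that takes a key and a circuit $M$ and outputs a pair $(\xi,\zeta)$. Its output is within TV distance $\tau$ of the following *ideal* law.

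- **Good real key:** $\xi$ is a random table and $\zeta=M(w)+\pi(c_\xi)+e$, where $|e|\le\ell^4$ and $e$ is independent of $\xi$. The law of $e$ may depend on $M$ and on the key.
- **Null key:** $\xi$ is a random table, and $\zeta$ is uniform in $\mathbb Z_q$ and independent of $\xi$.

The number $\tau$ depends on the key but not on $M$, and $\mathbb E\tau\le q^{-\ell}$.

*Proof.* Run the algorithm of Lemma 1, then add a uniformly random subset sum of the $R$ vectors in part 1 of the key. Call the result $(a,b)$.

We use the leftover hash lemma with side information [DORS08]. Let $\mathbf A\in\mathbb Z_q^{n\times R}$, $\rho\in\{0,1\}^R$ and $U\in\mathbb Z_q^n$ be independent and uniform. For any fixed $g:\{0,1\}^R\to\mathbb Z_q$,

$$\mathbb E_{\mathbf A}\,\mathrm{TV}\big((\mathbf A\rho,g(\rho)),(U,g(\rho))\big)\le\sqrt{q^{n+1}/2^R}.$$

For $n\le\ell+1$, this is at most $q^{-\ell}$.

For a real key, condition on $w$ and the errors. Take $n=\ell$, and let $g$ be the subset sum of the errors. Up to distance $\tau$, we get $b=\langle a,w\rangle+M(w)+e$, with $a$ uniform and independent of $e$. If the key is good, then $|e|\le\ell^4/2+R\ell\le\ell^4$.

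For a null key, take $n=\ell+1$. Then $(a,b)$ is uniform up to distance $\tau$. In both cases $M$ only translates the distribution, so $\tau$ does not depend on it.

Pad $a$ with uniform entries. Using the trace-dual basis, regard it as $(a_0,\dots,a_{t-1})\in(\mathbb F^r)^t$, so that $\langle a,w\rangle=\mathrm{Tr}\sum_ia_i\cdot w_i$. Put $F(T)=\sum_ia_iT^{t-1-i}$. Then $\pi(F\cdot W)=\langle a,w\rangle$. Draw $c_0$ uniformly, and output the table defined by $(c_0,F)$ together with $\zeta=b+\pi(c_0)$. ∎

When $M$ is chosen at random, the ideal table $\xi$ is independent of the pair consisting of $e$ and the randomness used to choose $M$.

**Lemma 3.** Let $S\le2^\ell$. Suppose a procedure of size $d^{O(1)}$ makes at most $2\ell$ calls to the ideal sampler and outputs one sample. Suppose its law is within $o(1/S)$ of $P_0$ for a null key, and within $o(1/S)$ of some member of $\mathcal P$ for each good real key. If a test of size $S$ distinguishes $P_0$ from $\mathcal P$, then $(Sd)^{O(1)}\ge2^{c\ell^\alpha}$.

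*Proof.* Given a key, run the procedure $S$ times with the actual sampler and apply the test. Replacing all calls by ideal calls changes the acceptance probability by $O(\ell Sq^{-\ell})=o(1)$. Given the key and its secret, the resulting samples are i.i.d. A real key is good with probability $1-o(1)$, so the advantage is at least $1/3-o(1)$. Now apply H($\alpha$). ∎

## 3. Proof of Theorem B

Suppose a test of size $S=d^C$ exists, with $C\ge1$. We may assume $\gamma\le1$. Since $\alpha>1/2$, we may decrease $m$ so that $m=o(\log d/\log\log d)$ and still $m/m_0\to\infty$.

Put $t=\lfloor\gamma m/(16C)\rfloor$, and let $Q$ be the largest power of $q$ not exceeding $d^{\gamma/(2t)}$. Since $2tq=(\log d)^{O(1)}=d^{o(1/t)}$, we have

$$L\le d^\gamma,\qquad \frac{2t}Q\le d^{-\gamma/(4t)},\qquad\Big(\frac{2t}Q\Big)^{m/2}\le d^{-2C}.\tag{3}$$

Let $f=Lh$, so that $|f|\le1$.

**One trial** consists of four steps.

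1. Draw $x\sim N(0,I)$ in $\mathbb R^I$.
2. Build a circuit $M$ with $x$ and fresh random bits hard-wired. On input $w$, it computes $v$ and outputs $y\Delta$, where $y\in\{\pm1\}$ and $\tilde f(x):=\mathbb E[y\mid x]$ approximates $f(\langle v,x\rangle)$.
3. Call the sampler to get $(\xi,\zeta)$. Form $x'$ by keeping the entries of $x$ where $\xi=0$ and resampling all the others.
4. Put $Y=\mathrm{sgn}(\zeta)$, with $\mathrm{sgn}(0)=0$. Accept $x'$ with probability $(1+Y)/2$.

For step 2, hard-wire a table of $f$ on a grid in $[-d,d]$ with inverse-polynomial spacing. If $f$ has variation $V$, then $\mathbb E\sup_{|z-G|\le s}|f(z)-f(G)|\le sV$. So a circuit of size $d^{O(1)}$ achieves

$$\mathbb E|\tilde f(x)-f(\langle v,x\rangle)|\le d^{-2C}.\tag{4}$$

We analyze the trial with the ideal sampler. For each fixed $\xi$, the vector $x'$ is standard Gaussian. Hence $x'$ is standard Gaussian and independent of $\xi$.

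**Null key.** Here $Y$ has mean zero and is independent of $x'$. An accepted sample is exactly standard Gaussian.

**Good real key.** Here $Y=\mathrm{sgn}(y\Delta+e+\pi(c_\xi))$, and $\mathrm{sgn}(y\Delta+e)=y$. The error $e$ may depend on $x$, but the following averaging removes it exactly.

For $\lambda\in\mathbb Z_q^*$, the map $\xi\mapsto\lambda\xi$ preserves the law of the table and its zero set. It multiplies $\pi(c_\xi)$ by $\lambda$. Average over $\lambda$, holding $x,y,e,x'$ fixed.

- If $\pi(c_\xi)=0$, the average of $Y$ is $y$.
- Otherwise, the argument of $\mathrm{sgn}$ ranges over all residues except $y\Delta+e$. Since $\mathrm{sgn}$ sums to zero on $\mathbb Z_q$, the average is $-y/(q-1)$.

Write $\kappa(c)=1$ if $\pi(c)=0$, and $\kappa(c)=-1/(q-1)$ otherwise. We have shown that

$$\mathbb E[Y\mid x']=\mathbb E_\xi\Big[\kappa(c_\xi)\,\mathbb E[\tilde f(x)\mid x',\xi]\Big].\tag{5}$$

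By (4), replacing $\tilde f(x)$ by $f(\langle v,x\rangle)$ changes (5) by at most $d^{-2C}$ in $L^1$. After this replacement, split the expectation into two cases.

*Case $c_\xi=0$.* This has probability $1/L$. Every coordinate on the curve is kept, so the contribution is $f(\langle v,x'\rangle)/L=h(\langle v,x'\rangle)$.

*Case $c_\xi\ne0$.* The polynomial $c_\xi$ has fewer than $2t$ roots, so a fraction $\rho\le2t/Q$ of the curve is kept. Thus $\langle v,x\rangle=\sqrt\rho\,G_1+\sqrt{1-\rho}\,G_2$ for standard Gaussians $G_1,G_2$, where $G_1$ is a function of $x'$ and $G_2$ is independent of $x'$. Averaging over $G_2$ multiplies the degree-$j$ Hermite coefficient of $f$ by $\rho^{j/2}$. By (3), the conditional expectation has $L^2$ norm at most

$$L\|h_{\le m}\|_2+\rho^{m/2}\|f\|_2=O(d^{-2C}).$$

Therefore $\mathbb E[Y\mid x']$ is within $O(d^{-2C})$ of $h(\langle v,x'\rangle)$ in $L^1$. An accepted sample has density proportional to $1+\mathbb E[Y\mid x']$ relative to the Gaussian. Its law is thus within $O(d^{-2C})=o(1/S)$ of $P_v^A$.

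For either type of key, a trial accepts with probability $1/2+o(1)$. Output the first accepted sample among $2\ell$ trials; all of them fail with probability $o(2^{-\ell})$. Since $t/m_0\to\infty$, we have $S\le2^\ell$ and $2^{c\ell^\alpha}=d^{\omega(1)}$. This contradicts Lemma 3. ∎

## 4. Proof of Theorem C

Take $Q=q$ and $t=\lfloor B^2/(400\log\log d)\rfloor$. By (2),

$$\ell=\Theta\Big(\frac{B^2\log d}{(\log\log d)^2}\Big)=\Omega(\log d),\qquad qL=q^{2t}\le e^{B^2/8}\le d .$$

This time we prepare $q$ possible values for each coordinate and let the table choose among them.

**The procedure** has three steps.

1. Draw independent standard Gaussians $X_{i,a}$ for $i\in I$ and $a\in\mathbb F$, and a uniform $u\in\mathbb Z_q$. For $c\in\mathcal C$, write
$$z_c=\frac1{\sqrt q}\sum_{s\in\mathbb F}X_{(s,W(s)),\,c(s)} .$$
2. Build a circuit $M$ with $X$ and $u$ hard-wired. On input $w$, it computes approximations $\tilde z_c$ to all the $z_c$, with error at most $4^{-\ell}$. If exactly one $c$ has $\theta(\tilde z_c)\ne0$, it outputs $3\ell^4\theta(\tilde z_c)-\pi(c)$. Otherwise it outputs $u$.
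3. Call the sampler to get $(\xi,\zeta)$, and set $x_i=X_{i,\xi(i)}$. If $|\zeta-3\ell^4j|\le\ell^4$ for an integer $j$ with $|j|\le\ell$, set $J=j$. Otherwise set $J=0$. Output $(x,J)$.

The circuit has size $d^{O(1)}$ because $L\le d$. With the ideal sampler, $\xi$ is independent of $(X,u)$. So $x$ is standard Gaussian. Conditionally on $(\xi,x)$, the unused entries of $X$ are independent standard Gaussians, and $u$ is uniform.

**Null key.** Here $J$ is independent of $x$. We have $|J|\le\ell$ and $\Pr[J\ne0]=O(\ell^5/q)$, so $\mathbb EJ^2\le1/4$. Let $P_0$ be this law.

**Good real key.** Put $z=\langle v,x\rangle$, which equals $z_{c_\xi}$. Call $x$ *typical* if:

- its $q$ entries on the curve are at most $\ell$ in absolute value;
- $|z|\le\ell-1$; and
- $z$ is farther than $4^{-\ell}$ from every discontinuity of $\theta$.

The probability that $x$ is not typical is $o(2^{-\ell})$. Fix a typical $x$ and any $\xi$, and write $c=c_\xi$.

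Any other $c'\in\mathcal C$ agrees with $c$ at fewer than $2t$ points. So $z_{c'}$ is conditionally Gaussian, with variance at most $1$ and mean at most $2t\ell/\sqrt q\le1$ in absolute value. A union bound gives

$$\Pr[\exists\,c'\ne c:\ \theta(\tilde z_{c'})\ne0\mid\xi,x]\le2Le^{-(B-2)^2/2}\le2/q .$$

Suppose this event does not occur. By typicality, $\theta(\tilde z_c)=\theta(z)$.

- If $\theta(z)\ne0$, then $M$ selects $c$ and the mask $\pi(c)$ cancels. So $\zeta=3\ell^4\theta(z)+e$, and $J=\theta(z)$.
- If $\theta(z)=0$, then $\zeta=u+\pi(c)+e$. Whatever $e$ is, $J=0$ unless $|u+\pi(c)|\le3\ell^5+2\ell^4$. That has probability $O(\ell^5/q)$.

Hence $\Pr[J\ne\theta(z)\mid x]\le\ell^{-4}\le1/\log d$. Since $|\theta(z)-z|\le B$ and $|J-z|\le2\ell$,

$$\mathbb E[(J-z)^2\mid x]\le B^2+4\ell^{-2}\le2B^2 .$$

Redefining $J=\theta(z)$ on atypical $x$ gives a $B$-hint and changes the law by $o(2^{-\ell})$. By Lemma 3, a distinguishing test has either $S>2^\ell$ or $(Sd)^{O(1)}\ge2^{c\ell^\alpha}$. Both imply the stated bound. ∎

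## 5. Proof of Theorem A

### Parts (a) and (b): mean and covariance

Let $j=1$ for the mean and $j=2$ for the covariance, and put $H_1(z)=z$ and $H_2(z)=z^2-1$. Suppose an estimator has error $o(\epsilon(\sqrt{\log d}/m_0)^j)$. Let $K\le\log\log d$ tend to infinity, and define

$$m=\lceil Km_0\rceil,\qquad D=\frac{\sqrt{\log d}}{K^2},\qquad Z=K\sqrt{\log d},\qquad\delta=\epsilon\Big(\frac Dm\Big)^j .$$

Choose $K$ to grow slowly enough that the estimator's error is $o(\delta)$. Note that $\delta=d^{-\gamma+o(1)}$.

Bernstein's inequality states that $|p'(0)|\le(m/D)\max_{[-D,D]}|p|$ for polynomials $p$ of degree at most $m$. By the Hahn–Banach and Riesz theorems, there is a signed measure $\nu_1$ on $[-D,D]$, of norm at most $m/D$, with $\int p\,d\nu_1=p'(0)$ for all such $p$.

Put $\nu_2=\nu_1*\nu_1$. Then $\nu_j$ is supported on $[-2D,2D]$, has norm at most $(m/D)^j$, and satisfies $\int p\,d\nu_j=p^{(j)}(0)$. Define

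$$\psi(z)=\int e^{sz-s^2/2}\,d\nu_j(s),\qquad g=H_j-\psi .$$

For $\deg p\le m$, Gaussian translation and integration by parts give

$$\mathbb E[\psi(G)p(G)]=\int\mathbb E\,p(G+s)\,d\nu_j(s)=\mathbb E\,p^{(j)}(G)=\mathbb E[H_j(G)p(G)].$$

So $g$ is orthogonal to all polynomials of degree at most $m$. Also $\mathbb E|\psi(G)|\le(m/D)^j$.

Next we truncate $g$. Since $DZ=o(\log d)$, both $|g|$ and $|g'|$ are at most $d^{o(1)}$ on $[-Z,Z]$. Since $\|e^{sG-s^2/2}\|_4=e^{3s^2/2}$, we have $\|g\|_4\le d^{o(1)}$. Hölder's inequality then gives

$$\|g\mathbf 1_{|z|>Z}\|_2\le\|g\|_4\Pr[|G|>Z]^{1/4}=d^{-\omega(1)} .$$

Let $h$ be $\delta g\mathbf 1_{|z|\le Z}$ minus its Gaussian mean. Then $|h|\le d^{-\gamma/2}$, the variation of $h$ is $d^{O(1)}$, and $\|h-\delta g\|_2=d^{-\omega(1)}$. So Theorem B applies to $A=(1+h)\phi$.

Let $N_1=N(\delta,1)$ and $N_2=N(0,1+2\delta)$. By its Hermite expansion, the density of $N_j$ is $(1+\delta H_j)\phi$ up to $O(\delta^2)$ in $L^1$. Therefore

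$$2\,\mathrm{TV}(A,N_j)\le\delta(m/D)^j+O(\delta^2)+d^{-\omega(1)}=(1+o(1))\epsilon .$$

Thus $P_v^A$ is within TV distance $\epsilon$ of $N(\delta v,I)$ when $j=1$, and of $N(0,I+2\delta vv^\top)$ when $j=2$. An estimator with error $o(\delta)$ distinguishes these laws from $N(0,I)$. This contradicts Theorem B.

### Part (c): regression

Since $\alpha>1/2$, we can choose an integer $B\le\sqrt{\log d}$ such that $B^2/(m_0\log\log d)\to\infty$ and the estimator's error is at most $\epsilon/(5B)$. For this $B$, the bound of Theorem C is superpolynomial.

Put $\delta=\epsilon/(2B)$. Given $(x,J)$, output $x$ together with

$$y\sim N(\delta J,\,1+\epsilon).$$

Let $\phi_{1+\epsilon}$ be the density of $N(0,1+\epsilon)$. The minimum over $u$ of $\frac{u^2}2-\frac{(u+s)^2}{2(1+\epsilon)}$ is $-\frac{s^2}{2\epsilon}$. So for all $u$ and $s$,

$$\phi_{1+\epsilon}(u+s)\ge\frac{e^{-s^2/(2\epsilon)}}{\sqrt{1+\epsilon}}\,\phi(u)\ge\Big(1-\frac\epsilon2-\frac{s^2}{2\epsilon}\Big)\phi(u).$$

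For a $B$-hint, take $u=y-\delta z$ and $s=\delta(z-J)$, and average over $J$ given $x$. Since $\mathbb E[s^2\mid x]\le2B^2\delta^2\le\epsilon^2$, the conditional density of $y$ satisfies

$$p(y\mid x)\ge(1-\epsilon)\,\phi(y-\langle\delta v,x\rangle)\quad\text{for all }x,y .$$

The difference of the two sides is $\epsilon$ times a probability density $Q_x$. So the data follow model (1) exactly, with $\beta=\delta v$ and $\sigma=1$. Under $P_0$, the same calculation with $z=0$ gives model (1) with $\beta=0$.

Comparing $\|\hat\beta\|$ with $\delta/2$ now distinguishes $P_0$ from the $B$-hints. This contradicts Theorem C. The same reduction, for general $B$, gives the quantitative bound stated after that theorem.

### Part (d): Massart halfspaces

Take $B=\lfloor\sqrt{\log d}\rfloor$. The bound of Theorem C is superpolynomial because $\alpha>1/2$. Label $x$ by $y=1$ if $J>0$, and by $y=-1$ otherwise.

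For a $B$-hint, these labels follow the halfspace $\{\langle v,x\rangle>B\}$ with Massart noise at most $1/\log d$. A hypothesis $H$ has error $\Pr[y=1]-\Gamma(H)$, where $\Gamma(H)=\mathbb E[y\mathbf 1_{H(x)=1}]$. So excess error at most $1/d$ implies

$$\Gamma(H)\ge(1-2/\log d)\Pr[G>B]-1/d\ge1/d .$$

Under $P_0$, the label is independent of $x$ and has negative mean, so $\Gamma(H)\le0$ for every $H$. Estimating $\Gamma(H)$ from $O(d^2)$ fresh samples gives a test that contradicts Theorem C.

### Part (e): Gaussian mixtures

We dilute the construction of [DKS17]. We may assume $k=o(\log d)$.

Gauss–Hermite quadrature gives a random variable $\Theta$ with $k$ atoms, all in $[-2\sqrt k,2\sqrt k]$, that matches $2k-1$ Gaussian moments. Put $s=1/(100k)$, and let $A'$ be the law of $\sqrt{1-s^2}\,\Theta+sG$, with $G$ independent of $\Theta$. It matches the same moments.

The component of $A'$ at an atom $\vartheta$, divided by $\phi$, is unimodal with maximum $e^{\vartheta^2/2}/s=d^{o(1)}$. So Theorem B applies to

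$$A=(1-\eta)N(0,1)+\eta A',\qquad\eta=d^{-\gamma/2}.$$

The set of points within $2s$ of a component mean has $A'$-measure at least $0.95$ and Gaussian measure at most $0.02$. Hence $P_v^A$, which is a mixture of $k+1$ Gaussians, is at TV distance at least $0.9\eta$ from $N(0,I)$.

Let $\phi_d$ be the density of $N(0,I)$. For a learned density $\hat p$, the distance to $N(0,I)$ equals $\mathbb E_{x\sim N(0,I)}(1-\hat p(x)/\phi_d(x))_+$. Sampling estimates it to within $\eta/10$ in polynomial time. Since $d^{-\gamma}=o(\eta)$, a learner gives a test that contradicts Theorem B. ∎

## 6. What remains open

1. The results use circular security, because the encrypted label depends on the secret key. I do not know a reduction from plain LWE.
2. The log log gaps remain. They come from the $\log q$ bits in each coordinate of the secret.
3. Theorem B needs a polynomially small perturbation. It does not give hardness of learning the mixtures in (e) to constant accuracy.
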